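\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fre}{\mathfrak{e}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ti}{\tilde}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\ca}{cap}
\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
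\newtheorem*{remarks}{Remarks}

\begin{document}

\title[The Isospectral Torus for General Compact Sets]{The Isospectral Torus\\ for General Compact Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fre\subset\bbR$ be any compact set of positive Lebesgue measure. We prove that all reflectionless Jacobi matrices on $\fre$ are almost periodic if and only if $\fre$ is a Parreau--Widom set for which the Direct Cauchy Theorem holds. Sufficiency is a theorem of Sodin and Yuditskii. The converse was known under three extra hypotheses, one of them the Parreau--Widom condition itself. Our starting point is a formula for the constant in the Christiansen--Simon--Zinchenko representation of Jost functions by theta functions. It shows that these Jost functions are real analytic on the isospectral torus of every finite gap set.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

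Let $\fre\subset\bbR$ be compact with Lebesgue measure $\abs{\fre}>0$, and put $\Omega=(\bbC\cup\{\infty\})\setminus\fre$. The gaps of $\fre$ are the bounded components of $\bbR\setminus\fre$. We write $\ca(\fre)$ for the logarithmic capacity, $\omega_z$ for harmonic measure at $z\in\Omega$, and $\rho=\omega_\infty$ for the equilibrium measure. The Green's function of $\Omega$ is $G(z,w)$, and $G(z)=G(z,\infty)$. See \cite{Ran} for these notions.

If $\fre$ is regular for the Dirichlet problem, $G$ has one critical point, $c_j$, in each gap and no others. A regular set with
\begin{equation} \label{1.1}
\PW(\fre)\equiv\sum_j G(c_j)<\infty
\end{equation}
is a \emph{Parreau--Widom set}. Such a set obeys the \emph{Direct Cauchy Theorem} (DCT) if every function in the Smirnov class of $\Omega$ that vanishes at $\infty$ and has Lebesgue integrable boundary values is the Cauchy integral of those values.

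Our Jacobi matrices are bounded and two-sided:
\[
(Ju)_n=a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1}, \qquad a_n>0,\ n\in\bbZ.
\]
The shift, $U$, is given by $a_n(UJ)=a_{n+1}(J)$ and $b_n(UJ)=b_{n+1}(J)$. Let $g_n(z)=\langle\delta_n,(J-z)^{-1}\delta_n\rangle$, and let $u^\pm(z)$ be the solutions of $Ju=zu$ that are $\ell^2$ at $\pm\infty$, with $u_0^\pm=1$. If $m$ is the $m$-function of the restriction of $J$ to $\{n\geq1\}$, then
\begin{equation} \label{1.2}
g_n=g_0u_n^+u_n^-, \qquad a_0(u_1^+-u_1^-)=1/g_0, \qquad u_1^+=-a_0m.
\end{equation}

The \emph{isospectral class}, $\calT_\fre$, consists of all $J$ with $\sigma(J)\subset\fre$ that are reflectionless on $\fre$, that is, $\Real g_n(x+i0)=0$ for all $n$ and a.e.\ $x\in\fre$. Equivalently \cite[Ch.~8]{Te},
\begin{equation} \label{1.3}
u_n^-(x+i0)=\overline{u_n^+(x+i0)} \quad\text{for all $n$ and a.e. } x\in\fre.
\end{equation}
We give $\calT_\fre$ the topology of entrywise convergence. If every nonempty relatively open subset of $\fre$ has positive measure, as is true for Parreau--Widom sets, then $\sigma(J)=\fre$ for all $J\in\calT_\fre$.

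When $\fre$ is a union of $\ell+1$ intervals, $\calT_\fre$ is a torus with coordinates $y_1,\dots,y_\ell$. The central result of Christiansen--Simon--Zinchenko \cite[Thm.~7.1]{CSZ} expresses the Jost function of $J\in\calT_\fre$ through theta functions:
\begin{equation} \label{1.4}
\calR(z;J)=\varphi(J)\prod_{j=1}^\ell\Theta(z;y_j), \qquad \frac{a_1(J)}{\ca(\fre)}=\frac{\varphi(UJ)}{\varphi(J)},
\end{equation}
with $\varphi$ continuous and positive. The character of $\calR$ then identifies $\calT_\fre$ with a compact abelian group on which $U$ is a translation. In particular, every $J\in\calT_\fre$ is almost periodic. One can try to go further at three levels.

\smallskip
\noindent{\bf (a) Finite gap sets.} In \cite{CSZ}, $\varphi$ is shown to be real analytic under a Diophantine condition on the harmonic measures of the bands, and the general case is left open. Theorem~\ref{T2.2} gives $\varphi$ in closed form and removes the condition. This is a short computation, and the formula is implicit in the reproducing kernel formulae of \cite{SY,PY}. What matters for us is that $\log\varphi$, suitably centered, has bounded sums along \emph{every} orbit of $U$.

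\smallskip
\noindent{\bf (b) Parreau--Widom sets.} Sodin--Yuditskii \cite{SY} proved that the torus picture survives for all Parreau--Widom sets with DCT; see \cite[Sect.~1]{Yu} for the statement in this generality. The closest result in the other direction is due to Volberg--Yuditskii \cite{VY}. They assume that $\fre$ is Parreau--Widom, that all $J\in\calT_\fre$ have purely absolutely continuous spectrum, and that the harmonic measures of the parts of $\fre$ to the left of the gaps are rationally independent modulo $1$. They then show that if DCT fails, no $J\in\calT_\fre$ is almost periodic.

\smallskip
\noindent{\bf (c) General sets.} Volberg and Yuditskii describe the Parreau--Widom hypothesis as probably technical. Without it, the products that define Jost and theta functions can diverge, and we know of no earlier result deriving it from almost periodicity. Alpan--Zinchenko \cite{AZ} recently derived it from a different property, boundedness of Widom factors.

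\medskip
Our main theorem determines exactly when the torus picture holds.

\begin{theorem} \label{T1.1}
Let $\fre\subset\bbR$ be compact with $\abs{\fre}>0$. The following are equivalent:
\begin{itemize}
\item[{\rm(i)}] Every $J\in\calT_\fre$ is almost periodic.
\item[{\rm(ii)}] The shift on $\calT_\fre$ is topologically conjugate to a translation of a compact abelian group.
\item[{\rm(iii)}] $\fre$ is a Parreau--Widom set and DCT holds.
\end{itemize}
\end{theorem}

\begin{remarks}
1. (iii) $\Rightarrow$ (ii) is the theorem of \cite{SY}, and (ii) $\Rightarrow$ (i) is immediate. The new part is (i) $\Rightarrow$ (iii).

2. ``Every'' cannot be replaced by ``some.'' The subcritical almost Mathieu operator is reflectionless on its spectrum, by \cite{BJ} and Kotani theory. For suitable Liouville frequencies this spectrum is not Parreau--Widom \cite[Thm.~3]{ALSZ}. By Theorem~\ref{T1.1}, such an operator is isospectral to a reflectionless matrix that is not almost periodic.

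3. We do not decide whether a Parreau--Widom set without DCT can carry some almost periodic elements once the other hypotheses of \cite{VY} are dropped.
\end{remarks}

Section~\ref{s2} treats finite gap sets. Section~\ref{s3} transfers the bound on orbit sums to all regular sets, as an inequality for character automorphic Hardy spaces. Section~\ref{s4} applies it to Parreau--Widom sets and shows that (i) forces DCT. Section~\ref{s5} shows that (i) forces regularity. Section~\ref{s6}, the main step, shows that (i) forces \eqref{1.1}, by counting the eigenvalues of truncations of one specially chosen matrix.

The function theory we use comes from Widom \cite{Wid}, Sodin--Yuditskii \cite{SY}, and Volberg--Yuditskii \cite{VY}. The last of these works with Haar measure on the full character group. We average over a single orbit instead, which is why no arithmetic hypothesis appears.

\section{Jost Functions for Finite Gap Sets} \label{s2}

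In this section, $\fre=\bigcup_{j=1}^{\ell+1}[\alpha_j,\beta_j]$ and $R(z)=\prod_j(z-\alpha_j)(z-\beta_j)$, with $\sqrt R\sim z^{\ell+1}$ at infinity. We first collect some standard facts; see \cite[Sect.~6]{CSZ} and \cite[Ch.~8]{Te}. For $J\in\calT_\fre$,
\begin{equation} \label{2.1}
g_0=-P_J/\sqrt R, \qquad P_J(z)=\prod_{j=1}^\ell(z-x_j),
\end{equation}
with $x_j$ in the closure of the $j$-th gap. If $x_j$ lies in the open gap, it is an eigenvalue of exactly one of the restrictions of $J$ to $\{n\geq1\}$ and $\{n\leq-1\}$. We put $\sigma_j=1$ in the first case and $\sigma_j=-1$ in the second. At a band edge, $\sigma_j$ plays no role.

The points $y_j=(x_j,\sigma_j\sqrt{R(x_j)})$ run independently over the $\ell$ real analytic circles of the curve $w^2=R(z)$ that lie over the gaps. They are the coordinates on $\calT_\fre$. The functions $u_n^\pm$ are the two branches of a meromorphic function on this curve. Its finite poles are the $y_j(J)$ and its finite zeros are the $y_j(U^nJ)$, with common points cancelling. At infinity,
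\begin{equation} \label{2.2}
u_n^\pm\sim(a_0\cdots a_{n-1}z^{-n})^{\pm1},
\end{equation}
where the product means $(a_n\cdots a_{-1})^{-1}$ if $n<0$. Finally,
\begin{equation} \label{2.3}
M(z)\equiv\int\frac{d\rho(x)}{x-z}=-\frac{\prod_j(z-c_j)}{\sqrt{R(z)}}, \qquad d\rho=\frac1\pi\abs{M}\,dx \ \text{ on }\fre.
\end{equation}

With the convention $G(\,\cdot\,,x)=0$ for $x\in\fre$, define
\begin{equation} \label{2.4}
\Lambda_J(z)=\sum_j\sigma_jG(z,x_j), \qquad f(J)=\Lambda_J(\infty)=\sum_j\sigma_jG(x_j).
\end{equation}

\begin{lemma} \label{L2.1}
The map $U$ and the function $f$ are real analytic on $\calT_\fre$. For all $n\in\bbZ$,
\begin{gather}
\log\abs{u_n^+/u_n^-}+2nG=\Lambda_J-\Lambda_{U^nJ}, \label{2.5}\\
\biggl(\frac{a_0\cdots a_{n-1}}{\ca(\fre)^n}\biggr)^2=e^{f(J)-f(U^nJ)}. \label{2.6}
\end{gather}
\end{lemma}

\begin{proof}
By the proof of \cite[Thm.~6.1]{CSZ}, $m$ is a constant multiple of $(p+\sqrt R)/P_J$. Here $p$ is the polynomial fixed by $p+\sqrt R=O(z^{\ell-1})$ and $p(x_j)=\sigma_j\sqrt{R(x_j)}$, so $p$ depends analytically on $J$. Moreover, $p^2-R$ is a nonzero multiple of $P_JP_{UJ}$. The zeros $\ti x_j$ of $P_{UJ}$ are simple, hence analytic in $J$, and so is $y_j(UJ)=(\ti x_j,-p(\ti x_j))$. On the $j$-th circle, $\sigma G(x)$ is a primitive of the analytic form $\prod_i(x-c_i)\,dx/w$. Thus $f$ is analytic.

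By \eqref{1.3}, $u_n^+/u_n^-$ is unimodular on the bands. Being meromorphic on the curve, it has no zeros or poles there, even at the edges. So both sides of \eqref{2.5} vanish on $\fre$. They have the same logarithmic singularities in $\Omega$, so they are equal. Letting $z\to\infty$ and using \eqref{2.2} gives \eqref{2.6}.
\end{proof}

Let $J_0$ be the base point used in \cite{CSZ}, for which $x_j=\beta_j$.

\begin{theorem} \label{T2.2}
For every finite gap set, the function in \eqref{1.4} is
\begin{equation} \label{2.7}
\varphi(J)=\exp\bigl(\tfrac12f(UJ_0)-\tfrac12f(UJ)\bigr).
\end{equation}
In particular, $\varphi(J)$ and $\calR(z;J)$ are real analytic in $J$.
\end{theorem}

\begin{proof}
Let $w_J=\pi^{-1}\Ima m$ on $\fre$. In \cite[(7.7)]{CSZ}, $\calR(\,\cdot\,;J)$ is defined on the universal cover of $\Omega$. It is the Blaschke product over the $x_j$ with $\sigma_j=1$, times the outer function with boundary modulus $(w_{J_0}/w_J)^{1/2}$. The theta functions equal $1$ at the base point over $\infty$, so
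\[
\log\varphi(J)=-\sum_{\sigma_j=1}G(x_j)+\frac12\int\log\frac{w_{J_0}}{w_J}\,d\rho.
\]
By \eqref{1.2} and \eqref{1.3},
\begin{equation} \label{2.8}
w_J=(2\pi a_0^2\abs{g_0})^{-1}.
\end{equation}
Since $\int\log\abs{P_J/P_{J_0}}\,d\rho=\sum_jG(x_j)$, we get $\varphi(J)=e^{-f(J)/2}a_0(J)/a_0(J_0)$. Now use \eqref{2.6} with $n=1$, together with $f(J_0)=0$. Analyticity of $\varphi$ follows from Lemma~\ref{L2.1}. That of $\calR$ follows since $\Theta$ is analytic in $y_j$ \cite[Sect.~5]{CSZ}.
\end{proof}

\begin{theorem} \label{T2.3}
For every finite gap set,
\[
\sup_{J\in\calT_\fre}\ \sup_{N\geq1}\ \biggl|\sum_{n=0}^{N-1}f(U^nJ)\biggr|<\infty.
\]
\end{theorem}

\begin{remark}
This reflects the classical formula $a_n^2=\ca(\fre)^2\theta_{n+1}\theta_{n-1}/\theta_n^2$ in terms of Riemann's theta function \cite[Ch.~9]{Te}. The proof below is elementary.
\end{remark}

\begin{proof}
Put $P=P_J$, and mark the data of $UJ$ with a tilde. Call $J$ generic if all $x_j$ and $\ti x_j$ lie in open gaps and $x_j\neq\ti x_j$. When $x_j$ is a band edge, $\ti x_j\neq x_j$, because $m$ has a pole at $y_j$ and a zero at $\ti y_j$. So the analytic function $x_j-\ti x_j$ does not vanish identically, and the generic $J$ form a dense open set.

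Let $V(x)=\lim_{z\to x}[G(z,x)+\log\abs{z-x}]$ and
\[
E(J)=\sum_{i\neq j}\sigma_i\sigma_jG(x_i,x_j)+\sum_i\biggl[V(x_i)+\log\biggl|\frac{P'(x_i)}{R(x_i)}\biggr|\biggr].
\]
Comparing $\Omega$ with a disk about $x$, and with the complement of the nearest band, shows that $V(x)-\log\dist(x,\fre)$ is bounded in the gaps. Hence $E$ is bounded. We claim that for generic $J$,
\begin{equation} \label{2.9}
2f(J)+2f(UJ)=E(J)-E(UJ).
\end{equation}

Let $h=\log\abs{u_1^+/u_1^-}$. By \eqref{1.2} and \eqref{2.1}, $u_1^+u_1^-=\ti P/P$ and $\abs{u_1^+-u_1^-}=\abs{R}^{1/2}/(a_0\abs{P})$. The branch $u_1^{\sigma_i}$ has a pole at $x_i$, the branch $u_1^{\ti\sigma_i}$ has a zero at $\ti x_i$, and in each case the other branch is finite. Therefore
\begin{align*}
\lim_{z\to x_i}\bigl[\sigma_ih+\log\abs{z-x_i}\bigr]&=\log\frac{\abs{R(x_i)}}{a_0^2\abs{P'(x_i)\ti P(x_i)}},\\
\lim_{z\to\ti x_i}\bigl[\ti\sigma_ih-\log\abs{z-\ti x_i}\bigr]&=\log\frac{a_0^2\abs{\ti P'(\ti x_i)P(\ti x_i)}}{\abs{R(\ti x_i)}}.
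\end{align*}
Take the same $2\ell$ limits in $h+2G=\Lambda_J-\Lambda_{UJ}$ and add them. On the left, $a_0$ cancels, and so does $\prod_i\abs{\ti P(x_i)}=\prod_i\abs{P(\ti x_i)}$. On the right, the mixed terms $\sigma_i\ti\sigma_jG(x_i,\ti x_j)$ cancel. What remains is \eqref{2.9}.

Summing \eqref{2.9} along the orbit bounds $\sum_{n<N}f(U^nJ)$, independently of $N$, whenever $J,\dots,U^{N-1}J$ are generic. Such $J$ are dense, and $f$ is continuous.
\end{proof}

\section{A Mean Value Inequality} \label{s3}

Now let $\fre$ be any regular compact set. A multivalued analytic function on $\Omega$ with single-valued modulus has a character $\chi$ of $\pi_1(\Omega)$. Let $B$ be such a function with $\abs{B}=e^{-G}$ and $B\sim\ca(\fre)/z$, and denote its character by $\chi_\fre$. The space $H^2(\chi)$ consists of those $F$ with character $\chi$ for which $\abs{F}^2$ has a harmonic majorant. $\norm{F}^2$ is the value of the least such majorant at $\infty$. Put
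\[
k(\chi)=\sup\{\abs{F(\infty)}^2 : F\in H^2(\chi),\ \norm{F}\leq1\}.
\]

For a finite gap set and $J\in\calT_\fre$, define $K_J$ by $K_J(\infty)>0$ and
\begin{equation} \label{3.1}
\log\abs{K_J}^2=\log\abs{g_0/M}-\sum_jG(\,\cdot\,,c_j)-\Lambda_J.
\end{equation}
This is a bounded analytic function with a character, $\chi_J$. Its zeros in $\Omega$ are the $x_j$ with $\sigma_j=1$. By \eqref{1.2} and \eqref{2.5},
\begin{equation} \label{3.2}
K_J(\infty)^2=e^{-\PW(\fre)-f(J)}, \qquad K_{U^nJ}=B^{-n}u_n^+K_J.
\end{equation}
Thus $\chi_{U^nJ}=\chi_J\chi_\fre^{-n}$. Comparing zeros and boundary moduli, $K_J/K_{J_0}$ is a constant multiple of $\calR(\,\cdot\,;J)$. By \cite[Thm.~7.3]{CSZ}, every character is therefore some $\chi_J$. The next lemma is from \cite{SY}.

\begin{lemma} \label{L3.1}
Let $\fre$ be a finite gap set. Then $\norm{K_J}=1$, and every bounded $F\in H^2(\chi_J)$ obeys $F(\infty)=K_J(\infty)\langle F,K_J\rangle$.
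\end{lemma}

\begin{proof}
$Fg_0/K_J$ is single-valued and analytic in $\Omega$, with at worst inverse square root growth at the band edges. On the two sides of $\fre$, $g_0=\pm i\abs{g_0}$ and $\abs{K_J}^2=\abs{g_0/M}$. By Cauchy's theorem and \eqref{2.3},
\[
\frac{F(\infty)}{K_J(\infty)}=\frac12\sum_\pm\int(F\overline{K_J})(x\pm i0)\,d\rho(x)=\langle F,K_J\rangle.
\]
Taking $F=K_J$ gives the norm.
\end{proof}

For $\veps>0$, put $\PW_\veps=\sum_j(G(c_j)-\veps)_+$. By regularity, this is a finite sum. It increases to $\PW(\fre)\in[0,\infty]$ as $\veps\downarrow0$. We only use $\veps$ different from all $G(c_j)$.

\begin{theorem} \label{T3.2}
Let $\fre$ be regular. There is $C_\veps<\infty$ so that for all characters $\chi$ and all $N\geq1$,
\begin{equation} \label{3.3}
\sum_{n=0}^{N-1}\log k(\chi\chi_\fre^{-n})\leq-N\PW_\veps+C_\veps.
\end{equation}
\end{theorem}

\begin{remark}
Exhaustion by level sets of $G$ goes back to Widom \cite{Wid}. Its advantage here is that it does not change the character of $B$. The consequence $\inf_nk(\chi_\fre^{-n})=0$ when \eqref{1.1} fails is a Hardy space counterpart of the unboundedness of Widom factors proved in \cite{AZ}.
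\end{remark}

\begin{proof}
Let $\Omega_\veps=\{G>\veps\}$. The function $G$ is concave on gaps and strictly increasing in $\abs{\Ima z}$. Hence $\partial\Omega_\veps$ consists of finitely many disjoint analytic Jordan curves, each symmetric in $\bbR$ and meeting $\bbR$ twice. Map the Jordan domain $\Omega_\veps\cap\bbC_+$ conformally onto $\bbC_+$, fixing $\infty$, and reflect. This identifies $\Omega_\veps$ with the complement of a finite gap set, $\fre_\veps$. Its Green's function is $G-\veps$. So $\PW(\fre_\veps)=\PW_\veps$, and $\chi_{\fre_\veps}$ is the restriction of $\chi_\fre$ to $\pi_1(\Omega_\veps)$.

Choose $J_\veps\in\calT_{\fre_\veps}$ whose character is the restriction of $\chi$. Any $F\in H^2(\chi\chi_\fre^{-n})$ is bounded on $\Omega_\veps$, and restriction does not increase its norm. By Lemma~\ref{L3.1} and \eqref{3.2},
\[
\log k(\chi\chi_\fre^{-n})\leq-\PW_\veps-f(U^nJ_\veps).
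\]
Now apply Theorem~\ref{T2.3} to $\fre_\veps$.
\end{proof}

\section{Parreau--Widom Sets} \label{s4}

In this section, $\fre$ is a Parreau--Widom set. We use the following facts from \cite[Sect.~2]{VY}, which need no further hypothesis. Each $H^2(\chi)$ has a closed subspace $\check H^2(\chi)$, with corresponding supremum $\check k(\chi)\leq k(\chi)$, so that:
\begin{itemize}
\item[(V1)] For a fixed character $\nu$, $k(\nu\chi^{-1})\check k(\chi)=e^{-2\PW(\fre)}$.
\item[(V2)] DCT holds if and only if $\check H^2(\chi)=H^2(\chi)$ for all $\chi$.
\item[(V3)] The products of $B^n$ with the normalized reproducing kernels of $H^2(\chi\chi_\fre^{-n})$ at $\infty$, $n\geq0$, are an orthonormal basis of $H^2(\chi)$. The same holds for the spaces $\check H^2$.
\item[(V4)] For each $\chi$, there is $J\in\calT_\fre$ with $a_n^2=\ca(\fre)^2k(\chi\chi_\fre^{-n-1})/k(\chi\chi_\fre^{-n})$. There is also $\check J\in\calT_\fre$ obeying the same formula with $\check k$.
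\end{itemize}

\begin{theorem} \label{T4.1}
If $\fre$ is a Parreau--Widom set and every $J\in\calT_\fre$ is almost periodic, then DCT holds.
\end{theorem}

\begin{proof}
Fix $\chi$ and put $r_n=\log k(\chi\chi_\fre^{-n})-\log\check k(\chi\chi_\fre^{-n})\geq0$. By (V1),
\[
r_n=\log k(\chi\chi_\fre^{-n})+\log k(\nu\chi^{-1}\chi_\fre^{n})+2\PW(\fre).
\]
Apply \eqref{3.3} to both terms, reading the second sum backwards, and let $\veps\downarrow0$. This gives $N^{-1}\sum_{n=0}^{N-1}r_n\to0$.

By (V1) and $\check k\leq k\leq1$, the coefficients $a_n$ and $\check a_n$ in (V4) are bounded away from zero. So $r_{n+1}-r_n=2\log(a_n/\check a_n)$ is almost periodic. Its absolute value has mean zero, so it vanishes identically. Thus $r_n$ is constant, and the constant is $0$.

We have shown $k(\chi)=\check k(\chi)$ for all $\chi$. The reproducing kernel of $\check H^2(\chi)$ is the projection of that of $H^2(\chi)$, and the two have equal norms, so they coincide. By (V3) and (V2), DCT holds.
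\end{proof}

The same inequality shows how much of the finite gap picture remains without DCT. For $J\in\calT_\fre$, one has $g_0/M=\prod_j(z-x_j)/(z-c_j)$, with $x_j$ in the closure of the $j$-th gap \cite[Sect.~3]{VY}. Define $\sigma_j$ as before. By \eqref{1.1} and Harnack's inequality, the sums in \eqref{2.4} and \eqref{3.1} converge. A bounded sequence is \emph{Weyl almost periodic} if it is a limit of almost periodic sequences in the seminorm $\limsup_N\sup_pN^{-1}\sum_{n=p}^{p+N-1}\abs{\,\cdot\,}$.

\begin{theorem} \label{T4.2}
Let $\fre$ be a Parreau--Widom set. Then \eqref{2.6} holds on $\calT_\fre$, and uniformly in $J\in\calT_\fre$,
\begin{equation} \label{4.1}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\log\frac{a_1\cdots a_n}{\ca(\fre)^n}=\frac12f(UJ).
\end{equation}
Moreover, every $J\in\calT_\fre$ has Weyl almost periodic coefficients.
\end{theorem}

\begin{remarks}
1. By \eqref{4.1}, the function \eqref{2.7} can be read off, up to normalization, from the coefficients of $J$, even when the orbit of $J$ is not dense.

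2. Weaker notions of almost periodicity for reflectionless Schr\"odinger operators are studied by Damanik--Li--Strungaru \cite{DLS}, and the last assertion may overlap with their results. Theorem~\ref{T4.2} is not needed for Theorem~\ref{T1.1}.
\end{remarks}

\begin{proof}
On a Parreau--Widom set, $\rho$ is absolutely continuous. Also, a Herglotz function that is meromorphic in $\Omega$, with poles $\lambda_j$ obeying $\sum G(\lambda_j)<\infty$, has bounded characteristic and no singular inner factor \cite[Thm.~D]{SY}; see also \cite{Chr}.

Now $u_1^+/u_1^-$ is $a_0^2$ times the product of the $m$-functions for $\{n\geq1\}$ and $\{n\leq0\}$. It is unimodular a.e.\ on $\fre$, and its zeros and poles are as in Section~\ref{s2}. This gives \eqref{2.5}, and hence \eqref{2.6} and \eqref{3.2}. Applying the same theorem to $g_0$ and $M$, and then Jensen's inequality,
\[
\log\abs{K_J(z)}^2\leq\int\log\abs{g_0/M}\,d\omega_z\leq\log\int\abs{g_0/M}\,d\omega_z.
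\]
So $\norm{K_J}^2\leq\pi^{-1}\int_\fre\abs{g_0}\,dx\leq1$.

By \eqref{3.2} and \eqref{3.3},
\[
\sum_{n=0}^{N-1}f(U^nJ)\geq-N(\PW(\fre)-\PW_\veps)-C_\veps.
\]
Reflecting $\bbZ$ preserves $\calT_\fre$, reverses $U$, and changes the sign of $f$. This gives the matching upper bound. So the averages of $f$ along orbits tend to zero uniformly, and \eqref{4.1} follows from \eqref{2.6}.

Let $J_\veps$ be as in the proof of Theorem~\ref{T3.2}, with $\chi=\chi_J$. Regard $K_n=K_{U^nJ}$ and $K_n^\veps=K_{U^nJ_\veps}$ as functions on $\Omega_\veps$. Put
\[
s_n=2\log\frac{K_n^\veps(\infty)}{K_n(\infty)}=\PW(\fre)-\PW_\veps+f(U^nJ)-f(U^nJ_\veps).
\]
By Lemma~\ref{L3.1}, $s_n\geq0$ and, in the norm of $\Omega_\veps$,
\[
\norm{K_n-K_n^\veps}^2\leq2-2e^{-s_n/2}\leq s_n.
\]
So the first two Taylor coefficients of $K_n$ and $K_n^\veps$ at $\infty$ differ by at most $C\sqrt{s_n}$, with $C$ independent of $\veps\leq1$. Those of $K_n^\veps$ are almost periodic in $n$, and $s_n$ has uniform mean $\PW(\fre)-\PW_\veps$, which tends to $0$. Hence those of $K_n$ are Weyl almost periodic. Finally, $K_n(\infty)\geq e^{-\PW(\fre)}$ and
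\[
BK_{n+1}/K_n=a_n\bigl(z^{-1}+b_{n+1}z^{-2}+\cdots\bigr).
\]
Thus $a_n$ and $b_{n+1}$ are Lipschitz functions of these coefficients.
\end{proof}

\section{Irregular Points} \label{s5}

\begin{theorem} \label{T5.1}
Let $\abs{\fre}>0$. If every $J\in\calT_\fre$ is almost periodic, then $\fre$ is regular.
\end{theorem}

\begin{remark}
The link between \eqref{5.1} below and point masses of reflectionless measures is well known; see \cite{PR,Yu}.
\end{remark}

\begin{proof}
Suppose $x_0\in\fre$ is irregular, and let $\fre^{(n)}=\{t\in\fre:2^{-n}<\abs{t-x_0}\leq2^{1-n}\}$. By Wiener's criterion \cite[Thm.~5.4.1]{Ran}, $\sum_nn/\log(2/\ca(\fre^{(n)}))<\infty$. So $\abs{\fre^{(n)}}\leq4\ca(\fre^{(n)})\leq8e^{-2n}$ for large $n$, and
\begin{equation} \label{5.1}
\int_\fre\frac{dt}{\abs{t-x_0}}<\infty.
\end{equation}

Define
\[
g(z)=\frac1{x_0-z}\exp\biggl(\frac12\int_\fre\frac{\sgn(x_0-t)}{t-z}\,dt\biggr).
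\]
Its boundary argument is $\pi/2$ a.e.\ on $\fre$, and $0$ or $\pi$ elsewhere. So $g$ is a Herglotz function without zeros or poles in $\bbC\setminus\fre$. By \eqref{5.1}, its measure has an atom at $x_0$. Write $-1/g=z-b_0+\int d\tau(t)/(t-z)$. The measure $\tau$ lives on $\fre$ and has a nonzero absolutely continuous part.

Let $J$ have this $b_0$, have $a_0^2=a_{-1}^2=\tau(\bbR)/2$, and have $\tau/\tau(\bbR)$ as the spectral measure of its restrictions to both $\{n\geq1\}$ and $\{n\leq-1\}$. Then $g_0=g$ and
\[
2a_0u_1^\pm=z-b_0\pm1/g.
\]
Hence $J\in\calT_\fre$, and $x_0$ is an eigenvalue of $J$. Let $\psi$ be a real unit eigenvector, and put $t_n=1+\sum_{j\leq n}\psi_j^2$.

We now apply the double commutation method \cite[Sect.~4]{GT}, \cite[Ch.~11]{Te}. It produces a Jacobi matrix $\ti J$, unitarily equivalent to $J$, with
\[
\ti a_n=a_n\sqrt{t_{n-1}t_{n+1}}/t_n.
\]
For $z\neq x_0$, the formula
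\[
\ti u_n=\frac1{\sqrt{t_nt_{n-1}}}\biggl(t_nu_n-\frac{a_n\psi_n(\psi_nu_{n+1}-\psi_{n+1}u_n)}{z-x_0}\biggr)
\]
takes solutions of $Ju=zu$ to solutions of $\ti J\ti u=z\ti u$ and preserves Wronskians. It visibly preserves square summability at either end, so $\ti g_n=g_0\ti u_n^+\ti u_n^-$. Its coefficients are real for real $z$. By \eqref{1.3}, $\ti g_n$ is purely imaginary a.e.\ on $\fre$, that is, $\ti J\in\calT_\fre$.

Now $\ti a_n-a_n\to0$ as $n\to\infty$. If both matrices are almost periodic, then $\ti a_n=a_n$ for all $n$. So $t_{n+1}/t_n$ is constant, hence equal to its limit $1$. This forces $\psi=0$, a contradiction.
\end{proof}

\section{Necessity of the Parreau--Widom Condition} \label{s6}

Let $\fre$ be regular, with $\abs{\fre}>0$ and infinitely many gaps. Let $[\alpha,\beta]$ be its convex hull. Enumerate the gaps, and call the first one $I=(\beta',\alpha')$. Removing only the first $m$ gaps from $[\alpha,\beta]$ leaves a finite gap set $\fre_m\supset\fre$. As $m\to\infty$, the Green's functions of $\fre_m$ increase to $G$, and the equilibrium measures converge weakly to $\rho$.

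Define $J_m\in\calT_{\fre_m}$ by placing each $x_j$ at the critical point for $\fre_m$, with
\begin{equation} \label{6.1}
\sigma_j=1 \text{ for the gaps to the left of } I, \qquad \sigma_j=-1 \text{ for the others}.
\end{equation}
Let $J^*$ be the entrywise limit of a subsequence of $(J_m)$.

We check that $J^*\in\calT_\fre$. Since $\int_\fre w_J\,dx\leq1$ and $\int_\fre\abs{g_0}\,dx\leq\pi$, \eqref{2.8} and the Schwarz inequality give $a_n(J_m)^2\geq\abs{\fre}^2/2\pi^2$. So $a_n(J^*)>0$. Strong convergence gives $\sigma(J^*)\subset\fre$. The boundary arguments of the $g_n$ converge weak-$*$ and equal $\pi/2$ a.e.\ on $\fre$, so $J^*$ is reflectionless on $\fre$.

Fix $x_*\in I$. For a matrix $J$ with no spectrum in $I$, let $\calN[p,q]$ be the number of eigenvalues above $x_*$ of its restriction to $\{p,\dots,q\}$. Decoupling this block is a perturbation of rank four, so the block has at most four eigenvalues in $I$. Put
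\[
N_n=\begin{cases}\calN[1,n], & n\geq0,\\ -\calN[n+1,0], & n<0,\end{cases} \qquad d_n=N_n-n\rho([\alpha',\beta]).
\]
The following estimate is the heart of the paper.

\begin{theorem} \label{T6.1}
There is a constant $C$ so that for $J=J^*$ and all $n\in\bbZ$,
\begin{equation} \label{6.2}
d_n\leq C, \qquad -\log k(\chi_\fre^{-n})\leq C(1+\abs{d_n}+\abs{d_{-n}}).
\end{equation}
\end{theorem}

Before proving it, we show that it yields the main theorem. The next lemma is a discrete form of the bounded deviation of the rotation number in a gap; compare Johnson--Moser \cite{JM}.

\begin{lemma} \label{L6.2}
If $J$ is almost periodic and has no spectrum in $I$, there is $\kappa$ with $\sup_{n\in\bbZ}\abs{N_n-\kappa n}<\infty$.
\end{lemma}

\begin{proof}
If $\norm{U^pJ-J}<\dist(x_*,\partial I)$, the min-max principle shows that translating a block by $p$ changes $\calN$ by at most $4$. Such $p$ are relatively dense, and translating by $1$ changes $\calN$ by at most $1$. So $\calN[p+1,p+n]=\calN[1,n]+O(1)$, uniformly in $p$ and $n$. Joining two adjacent blocks is a perturbation of rank two. Hence $N_{n+p}-N_n-N_p$ is bounded on $\bbZ^2$, and the claim follows from Fekete's lemma on subadditive sequences.
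\end{proof}

\begin{corollary} \label{C6.3}
If $J^*$ is almost periodic, then $\PW(\fre)<\infty$.
\end{corollary}

\begin{proof}
By Lemma~\ref{L6.2}, $d_n=\kappa'n+O(1)$ for some $\kappa'$. Since $d_n\leq C$ for both signs of $n$, we have $\kappa'=0$. So $d_n$ is bounded, and \eqref{6.2} gives $\log k(\chi_\fre^{-n})\geq-C'$ for all $n$. By Theorem~\ref{T3.2}, $\PW_\veps\leq C'$ for all $\veps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Only (i) $\Rightarrow$ (iii) remains. By Theorem~\ref{T5.1}, $\fre$ is regular. It is Parreau--Widom by Corollary~\ref{C6.3}, or trivially if it has finitely many gaps. By Theorem~\ref{T4.1}, DCT holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T6.1}]
In Steps 1--4, we prove \eqref{6.2} for $\frf=\fre_m$ and $J=J_m$ with $m$ large. There $G,\rho,\omega_z,B,k,c_j,d_n$ refer to $\frf$ and $J$. All constants, including those in $O(1)$ terms, are independent of $m$ and $n$. We write $x_j,\sigma_j$ for the data of $U^nJ$. By the choice of $J$, $g_0=M$, so
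\begin{equation} \label{6.3}
\int\abs{u_n^\pm}^2\,d\rho=\int\abs{g_n/g_0}\,d\rho=\frac1\pi\int_\frf\abs{g_n}\,dx\leq1.
\end{equation}

Put $\frf_l=\frf\cap[\alpha,\beta']$, $\frf_r=\frf\cap[\alpha',\beta]$, and
\[
A=(\bbC\cup\{\infty\})\setminus([\alpha,\beta']\cup[\alpha',\beta]).
\]
Fix three disjoint closed annuli in $A$, centered at $\beta$, that cross $I$ to the left of the critical point of $\fre$ in $I$. For large $m$, they all surround $c_1$ and stay a fixed distance from it. Below, $\gamma$ is a circle centered at $\beta$ in one of these annuli, avoiding the zeros and poles of the functions at hand. Let $\flux(v)$ be the integral over $\gamma$ of the outward normal derivative of $v$, divided by $2\pi$. Thus $\flux(\log\abs{u})$ is the winding number of $u$, and $\flux(G)=\rho(\frf_r)$. Define
\[
v_n^\pm=\log\abs{u_n^\pm}\pm nG.
\]

\smallskip
\noindent{\it Step 1: $\flux(v_n^+)=-d_n+O(1)$.}
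For $n\geq1$, let $p_{n-1}$ be the orthonormal polynomial whose zeros are the eigenvalues of the block $\{1,\dots,n-1\}$. The $n$-th diagonal resolvent entry of the restriction of $J$ to $\{j\geq1\}$ is $-p_{n-1}u_n^+/a_0$. This is a Herglotz function, so its winding number on $\gamma$ is $0$ or $\pm1$. Hence $u_n^+$ has winding number $-N_n+O(1)$. For $n<0$, the same follows from $u_n^+(J)=1/u_{-n}^+(U^nJ)$. Adding $n\flux(G)$ proves the claim.

\smallskip
\noindent{\it Step 2: Two positive harmonic functions.}
Let $\sum_l$ and $\sum_r$ run over the gaps of $\frf$ strictly to the left and right of $I$. By \eqref{1.2}, \eqref{2.5}, and \eqref{6.1},
\begin{equation} \label{6.4}
2v_n^\pm=\log\abs{g_n/g_0}\pm\bigl(Q_l-Q_r-G(\,\cdot\,,c_1)-\sigma_1G(\,\cdot\,,x_1)\bigr),
\end{equation}
where
\[
Q_l=\sum\nolimits_l\bigl[G(\,\cdot\,,c_j)-\sigma_jG(\,\cdot\,,x_j)\bigr], \qquad Q_r=\sum\nolimits_r\bigl[G(\,\cdot\,,c_j)+\sigma_jG(\,\cdot\,,x_j)\bigr].
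\]
We claim that
\begin{equation} \label{6.5}
Q_l=\Pi_l+O(1), \qquad Q_r=\Pi_r+O(1),
\end{equation}
where the errors are harmonic in $A$ and $O(1)$ on each compact subset of $A$. Here $\Pi_r\geq0$ is harmonic off $\frf_l\cup[\alpha',\beta]$ and vanishes continuously on $\frf_l$. The function $\Pi_l$ has the mirror image properties.

Let $q_r=\prod_r(z-x_j)/(z-c_j)$, and define $q_l$ likewise. Then
\begin{equation} \label{6.6}
\frac{g_n}{g_0}=q_lq_r\,\frac{z-x_1}{z-c_1}, \qquad \bigl|\log\abs{q_r(z)}\bigr|\leq\frac{\beta-\alpha}{\dist(z,[\alpha',\beta])},
\end{equation}
with a similar bound for $q_l$. The Poisson--Jensen formula says
\[
\sum\nolimits_r\bigl[G(z,c_j)-G(z,x_j)\bigr]=\log\abs{q_r(z)}-\int\log\abs{q_r}\,d\omega_z.
\]
Write $\log=\log^+-\log^-$ and put
\[
\Pi_r(z)=\int_{\frf_r}\log^-\abs{q_r}\,d\omega_z+\sum\nolimits_r(1+\sigma_j)G(z,x_j).
\]
Then
\[
Q_r-\Pi_r=\log\abs{q_r}-\int_{\frf_l}\log\abs{q_r}\,d\omega_z-\int_{\frf_r}\log^+\abs{q_r}\,d\omega_z.
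\]
The first two terms are $O(1)$ by \eqref{6.6}. By Harnack's inequality in $A$, it suffices to bound the third at $z=\infty$. On $\frf_r$, \eqref{6.6} gives
\[
\log^+\abs{q_r(x)}\leq C+\abs{g_n/g_0}+\log^-\abs{x-x_1}.
\]
The $\rho$-integral of the right side is bounded, by \eqref{6.3} and
\[
\int\log\abs{x-x_1}\,d\rho(x)\geq\log\ca(\frf)\geq\log\ca(\fre).
\]
This proves \eqref{6.5} for $Q_r$. The proof for $Q_l$ is the same, with $1-\sigma_j$ in place of $1+\sigma_j$.

\smallskip
\noindent{\it Step 3: The two fluxes add.}
We claim that for some $c>0$,
\begin{equation} \label{6.7}
\flux(\Pi_r)\leq-c\,\Pi_r(\infty), \qquad \flux(\Pi_l)\geq c\,\Pi_l(\infty).
\end{equation}
These fluxes do not depend on $\gamma$. Fix one such circle, $\gamma_0$. By Harnack's inequality, $\Pi_r\geq c'\Pi_r(\infty)$ on $\gamma_0$. Let $h$ be the harmonic measure of $\gamma_0$ in the exterior of $\gamma_0$ with $\frf_l$ removed. In that domain, $\Pi_r-c'\Pi_r(\infty)h$ is nonnegative, and it vanishes on $\frf_l$. Deforming the contour onto $\frf_l$ shows that its flux is at most $0$.

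Next, $-2\pi\flux(h)$ is the Dirichlet integral of $h$, that is, the capacity of the condenser $(\gamma_0,\frf_l)$. This is at least the capacity of $(\gamma_0,\fre\cap[\alpha,\beta'])$, which is positive since $\fre$ is regular. The first inequality in \eqref{6.7} follows. The second is proved in the same way, using the interior of $\gamma_0$.

Now take fluxes in \eqref{6.4}. The Herglotz functions $g_n$ and $g_0$ have winding numbers $0$ or $\pm1$. The flux of $G(\,\cdot\,,x)$ is, up to sign, a harmonic measure. By Step 1, \eqref{6.5}, and \eqref{6.7},
\begin{equation} \label{6.8}
0\leq c\bigl(\Pi_l(\infty)+\Pi_r(\infty)\bigr)\leq C-2d_n.
\end{equation}
This proves the first part of \eqref{6.2}. It is here that the opposite signs in \eqref{6.1} are used.

\smallskip
\noindent{\it Step 4: Gluing.}
Put $D=1+\abs{d_n}+\abs{d_{-n}}$. For a fixed $\delta>0$, one of the three annuli, $X$, is at distance at least $\delta$ from both $x_1(U^nJ)$ and $x_1(U^{-n}J)$. On $X\cup\{\infty\}$, the terms in \eqref{6.4} coming from the gap $I$ are $O(1)$, both for $n$ and for $-n$. By \eqref{6.4}--\eqref{6.6}, \eqref{6.8}, and Harnack's inequality,
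\begin{equation} \label{6.9}
\abs{v_n^+}+\abs{v_{-n}^-}\leq CD \quad\text{on } X\cup\{\infty\}.
\end{equation}
So $u_n^+/u_{-n}^-$ is analytic and zero-free on $X$. The logarithm of its modulus is $v_n^+-v_{-n}^-=O(D)$, and its winding number, $p$, is therefore $O(D)$.

Fix real points $w_1,w_2>\beta$, with $w_1$ inside and $w_2$ outside all three annuli. Put $\varpi=(z-w_1)/(z-w_2)$. On $X$, we can write $u_n^+/u_{-n}^-=\varpi^pe^\phi$, where $\phi$ is single-valued and $\Real\phi=O(D)$. On a slightly smaller annulus, $\phi$ is within $O(D)$ of an imaginary constant. Let $\gamma$ be the middle circle of $X$. Laurent's decomposition gives $\phi=\phi_0+\phi_\infty$, with $\phi_0$ analytic on and inside $\gamma$, and $\phi_\infty$ analytic on and outside $\gamma$, including at $\infty$. Their real parts are $O(D)$ there. The two formulae
\[
u=\begin{cases}u_n^+e^{-\phi_0} & \text{inside }\gamma,\\ u_{-n}^-\varpi^pe^{\phi_\infty} & \text{outside }\gamma\end{cases}
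\]
agree near $\gamma$, so they define a meromorphic function off $\frf$. By \eqref{6.1}, all finite poles of $u_n^+$ lie outside $\gamma$, and all those of $u_{-n}^-$ lie inside. So the only possible finite pole of $u$ is $w_2$, of order at most $\abs{p}$.

To remove it, let $s(z)=\exp(\frac12\int_\fre\frac{dt}{t-z})$. This function has positive real part on $\Omega$, and $0<s(w_2)<1=s(\infty)$. So $\theta=(s-s(w_2))/(s+s(w_2))$ is bounded by $1$, vanishes at $w_2$, and does not vanish at $\infty$. It does not depend on $m$. Then
\[
F=B^{-n}u\,\theta^{\abs{p}}
\]
is bounded and analytic off $\frf$, with character $\chi_\frf^{-n}$. By \eqref{6.3}, $\norm{F}\leq e^{CD}$. By \eqref{6.9}, $\abs{F(\infty)}\geq e^{-CD}$. This proves the second part of \eqref{6.2} for $\frf$.

\smallskip
\noindent{\it Step 5: The limit.}
Fix $n$, and let $m\to\infty$ along the subsequence defining $J^*$. Finite blocks have simple eigenvalues, which converge. So $\abs{d_{\pm n}(J_m)-d_{\pm n}(J^*)}\leq2$ for large $m$. This gives the first part of \eqref{6.2} for $J^*$.

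Let $F_m$ be the functions of Step 4, normalized to have norm one, and let $B_m$ be the function $B$ for $\fre_m$. The least harmonic majorants of $\abs{F_m}^2$ equal $1$ at $\infty$, and the complements of $\fre_m$ increase to $\Omega$. By the theorems of Harnack and Montel, along a further subsequence, these majorants and the single-valued functions $B_m^nF_m$ converge locally uniformly in $\bbC\setminus\fre$. Multiplying the latter limit by $B^{-n}$ gives $F\in H^2(\chi_\fre^{-n})$ with $\norm{F}\leq1$. By the maximum principle near $\infty$, $\abs{F(\infty)}=\lim\abs{F_m(\infty)}$. This gives the second part of \eqref{6.2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} G.~Alpan and M.~Zinchenko, \emph{A four-way Szeg\H{o} theorem for $L^p$ extremal polynomials on subsets of $\bbR$}, arXiv:2608.17321.

\bibitem{ALSZ} A.~Avila, Y.~Last, M.~Shamis, and Q.~Zhou, \emph{On the abominable properties of the almost Mathieu operator with well approximated frequencies}, arXiv:2110.07974.

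\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. \textbf{108} (2002), 1203--1218.

\bibitem{Chr} J.~S.~Christiansen, \emph{Szeg\H{o}'s theorem on Parreau--Widom sets}, Adv. Math. \textbf{229} (2012), 1180--1204.

\bibitem{CSZ} J.~S.~Christiansen, B.~Simon, and M.~Zinchenko, \emph{Finite gap Jacobi matrices, I. The isospectral torus}, Constr. Approx. \textbf{32} (2010), 1--65; arXiv:0810.3273.

\bibitem{DLS} D.~Damanik, L.~Li, and N.~Strungaru, \emph{Almost periodicity properties arising from the Sodin--Yuditskii theory}, arXiv:2610.36403.

\bibitem{GT} F.~Gesztesy and G.~Teschl, \emph{Commutation methods for Jacobi operators}, J. Differential Equations \textbf{128} (1996), 252--299.

\bibitem{JM} R.~Johnson and J.~Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 403--438.

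\bibitem{PY} F.~Peherstorfer and P.~Yuditskii, \emph{Asymptotic behavior of polynomials orthonormal on a homogeneous set}, J. Anal. Math. \textbf{89} (2003), 113--154.

\bibitem{PR} A.~Poltoratski and C.~Remling, \emph{Reflectionless Herglotz functions and Jacobi matrices}, Comm. Math. Phys. \textbf{288} (2009), 1007--1021.

\bibitem{Ran} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{SY} M.~Sodin and P.~Yuditskii, \emph{Almost periodic Jacobi matrices with homogeneous spectrum, infinite-dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions}, J. Geom. Anal. \textbf{7} (1997), 387--435.

\bibitem{Te} G.~Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, American Mathematical Society, 2000.

\bibitem{VY} A.~Volberg and P.~Yuditskii, \emph{Kotani--Last problem and Hardy spaces on surfaces of Widom type}, Invent. Math. \textbf{197} (2014), 683--740; arXiv:1210.7069.

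\bibitem{Wid} H.~Widom, \emph{$\mathcal{H}_p$ sections of vector bundles over Riemann surfaces}, Ann. of Math. \textbf{94} (1971), 304--324.

\bibitem{Yu} P.~Yuditskii, \emph{On the Direct Cauchy Theorem in Widom domains: positive and negative examples}, Comput. Methods Funct. Theory \textbf{11} (2011), 395--414; arXiv:1007.4901.

\end{thebibliography}

\end{document}
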